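\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}
\title{The maximal rate of quantum transport for quasiperiodic Schr\"odinger operators with $C^r$ potentials and positive Lyapunov exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a uniformly positive Lyapunov exponent does not prevent power-law spreading of wave packets for quasiperiodic Schr\"odinger operators with Diophantine frequency and finitely smooth potential. For every $r>0$ and every frequency of Roth type, the supremum of the transport exponents over all $C^r$ potentials with uniformly positive Lyapunov exponent is exactly $1/(1+r)$. The upper bound holds for all phases, and the examples spread for almost every phase. In particular, continuity of the Lyapunov exponent cannot be dropped from the known theorems on vanishing of transport exponents for any finite $r$, but it can be dropped for $C^\infty$ potentials.
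\end{abstract}

\section{Introduction}

Fix an irrational $\omega$. A continuous function $f:\T=\R/\Z\to\R$ and a phase $\theta\in\T$ define the operator
\begin{equation}\label{op}
(H_{f,\theta}\psi)(n)=\psi(n-1)+\psi(n+1)+f(\theta+n\omega)\psi(n)
\end{equation}
on $\ell^2(\Z)$. We ask how fast a wave packet can spread under this operator if the Lyapunov exponent is bounded away from zero and $f$ has only finitely many derivatives.

Positive Lyapunov exponents are usually read as a sign that there is no transport. Arithmetic can spoil this: at Liouville frequencies the motion may be almost ballistic along a sequence of times \cite{Last,JZ,Hae}. A single energy at which the exponent vanishes can also produce power-law transport, as in the random polymer models \cite{JSS}. It is natural to expect that, once both are excluded, the moments of the position grow more slowly than any power of time.

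Damanik and Tcheremchantsev \cite{DT07,DT08} proved this for trigonometric polynomials $f$. Jitomirskaya and Mavi \cite{JM17} asked what follows from positivity of the exponent under weak regularity assumptions. They obtained the same conclusion for all piecewise H\"older $f$, provided that the Lyapunov exponent is also \emph{continuous} in the energy. Without continuity their estimates confine a part of the wave packet, but do not bound its moments. Han and Jitomirskaya \cite{HJ} extended this theory to base dynamics of zero entropy. When large deviation estimates are available, the moments are known to grow at most like a power of $\log t$; see \cite{JP,SS}, and \cite{LW} for sharp results.

Outside the analytic class continuity is a real restriction. Wang and You \cite{WY13,WY18} showed that the exponent can be discontinuous in a smooth potential, and Xu and Zhang \cite{XZ} found a Gevrey potential for which it is discontinuous in the energy. To our knowledge it has remained open whether uniform positivity alone forces the transport exponents to vanish for H\"older or finitely smooth $f$. We show that it does not, and we find the best bound that it does imply.

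Let $\nu_f$ be the density of states measure of (\ref{op}). The Lyapunov exponent is given by the Thouless formula
\begin{equation}\label{thouless}
L_f(z)=\int\log|z-x|\,d\nu_f(x),\qquad z\in\mathbb C .
\end{equation}
We refer to \cite{DF} for this and other standard facts. For $p>0$, the moments of the position and the transport exponents are
\[
M_p(t)=\frac12\sum_{m=0,1}\ \sum_{n\in\Z}(1+|n|)^p\,|\langle e^{-itH_{f,\theta}}\delta_m,\delta_n\rangle|^2,
\]
\[
\beta^+(p)=\limsup_{t\to\infty}\frac{\log M_p(t)}{p\log t},\qquad
\beta^-(p)=\liminf_{t\to\infty}\frac{\log M_p(t)}{p\log t}.
\]
For non-integer $r$, $C^r$ is the H\"older class. We say that $\omega$ is of \emph{Roth type} if the denominators of its continued fraction approximants satisfy $\log q_{n+1}/\log q_n\to1$. This holds for almost every $\omega$ and for all algebraic irrationals, in particular for the golden mean.

We prove the following.

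\begin{theorem}\label{main}
Let $\omega$ be of Roth type and let $r>0$.
\begin{enumerate}
\item If $f\in C^r(\T)$ and $\inf_\R L_f>0$, then $\beta^+(p)\le \dfrac1{1+r}$ for all $\theta$ and all $p>0$.
\item For all $\eps,\gamma>0$ there is $f\in C^r(\T)$ such that $L_f\ge\gamma$ on $\R$ and, for almost every $\theta$,
\[
\beta^+(p)\ge\Big(1-\frac1p\Big)\frac1{1+r}-\eps\qquad\text{for all }p\ge1 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}\
\begin{enumerate}
\item By \cite{JM17}, the Lyapunov exponent in part 2 is discontinuous in the energy whenever the lower bound is positive for some $p$. So the continuity hypothesis of \cite{JM17} cannot be removed for any finite $r$.
\item The two bounds meet as $p\to\infty$ and $\eps\to0$. We do not determine the optimal value for a fixed $p$. For $p=2$ it lies between $\frac1{2(1+r)}$ and $\frac1{1+r}$.
\item For small $r$ the high moments are almost ballistic along a sequence of times, although the frequency may be the golden mean and the Lyapunov exponent arbitrarily large.
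\item The bound $\beta^-(p)\le1/(1+r)$ holds for every irrational $\omega$; see Theorem~\ref{upper}.
\end{enumerate}
\end{remark}

Combining the two parts, and applying part 1 with large $r$, we get

\begin{corollary}
Let $\omega$ be of Roth type. The supremum of $\beta^+(p)$ over all $p>0$, all $\theta$ and all $f\in C^r(\T)$ with $\inf_\R L_f>0$ equals $1/(1+r)$. If $f\in C^\infty(\T)$ and $\inf_\R L_f>0$, then $\beta^+(p)=0$ for all $p$ and $\theta$.
\end{corollary}

For the upper bound we replace $f$ by a trigonometric polynomial of high degree, a device from \cite{JM14,JM17}, and estimate the dynamics by a contour integral as in \cite{DT08}. The replacement is made at a distance of about $T^{-r/(1+r)}$ from the real axis, where it is harmless. Harnack's inequality then carries the estimate down to the distance $1/T$.

For the lower bound we place, along every orbit, resonant sites of almost the same energy at almost equal distances $Q$. They form a band of width roughly $b=e^{-\Lambda Q}$, where $\Lambda$ is the decay rate between them. A perturbation of size a little above $b$ is small in $C^r$ even if it varies on the scale $1/R$, for $R$ a little below $b^{-1/r}$. We use one such perturbation to make the band conducting on orbit segments of length $R$, which a particle then crosses in a time of about $R/b\approx R^{1+r}$. Away from these segments we use another to detune the band, and this keeps the Lyapunov exponent positive. Exponentially precise resonances in smooth potentials go back to \cite{WY13,WY18}. Smoothing the density of states by perturbations that are constant on long orbit segments is an idea from \cite{Av,AD}, and random variations of the sampling function appear in \cite{Chan}.

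Section~\ref{cf} contains the arithmetic facts and a more precise form of the upper bound. Section~\ref{cx} studies the Lyapunov exponent at complex energies, and Section~\ref{ub} proves the upper bound. Section~\ref{gf} treats sparse perturbations. The construction is carried out in Section~\ref{res} and completed in Section~\ref{end}.

\section{Denominators and return times}\label{cf}

Let $p_n/q_n$ be the continued fraction approximants of $\omega$. We call the $q_n$ \emph{denominators}. Recall \cite{Kh} that
\begin{equation}\label{cfe}
\frac1{2q_{n+1}}<|q_n\omega-p_n|<\frac1{q_{n+1}},
\end{equation}
and that the points $j\omega$, $0\le j<q_n$, are at least $1/(2q_n)$ apart. If $q$ is a denominator and $u$ has bounded variation, the Denjoy--Koksma inequality \cite{Her79} states that for all $\theta$
\begin{equation}\label{DK}
\Big|\sum_{0\le n<q}u(\theta+n\omega)-q\int_\T u\Big|\le \operatorname{Var}u .
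\end{equation}
The first return time to an interval is a step function on that interval with at most two jumps. We also use the following standard consequence of (\ref{cfe}).

\begin{lemma}\label{roth}
Let $\omega$ be of Roth type and $\delta>0$. For all large $X$ there is a denominator in $[X,X^{1+\delta}]$, and the time between consecutive visits of any orbit to any interval of length $1/X$ lies in $[X^{1-\delta},X^{1+\delta}]$.
\end{lemma}

The upper bound takes the following form for general frequencies.

\begin{theorem}\label{upper}
Let $\omega$ be irrational, $f\in C^r(\T)$ and $L_f\ge\gamma>0$ on $\R$. For every $p>0$ there is $C_p$ such that, for all large denominators $q$ and all $\theta$,
\[
M_p(t)\le C_p\,q^p\qquad\text{for }\ 0\le t\le \frac{q^{1+r}}{(\log q)^{4r+3}} .
\]
\end{theorem}

This gives $\beta^-(p)\le1/(1+r)$. If $q_{n+1}\le q_n^\tau$ for large $n$, it gives $\beta^+(p)\le\tau/(1+r)$. Part 1 of Theorem~\ref{main} follows.

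\section{The Lyapunov exponent at complex energies}\label{cx}

In this section all potentials are bounded by a fixed number, on which the constants $C$ may depend. We write $z=x+iy$ with $0<y\le1/2$. By (\ref{thouless}), $L_f(x+iy)$ is increasing in $y$ and tends to $L_f(x)$ as $y\to0$.

\subsection{Comparison estimates}

Let $P^f_M(\theta,z)$ be the determinant of the restriction of $z-H_{f,\theta}$ to $[1,M]$, and let $u_M^f=M^{-1}\log|P_M^f|$.

\begin{lemma}\label{comp}\
\begin{enumerate}
\item[(a)] Both $|L_f(z)-L_g(z)|$ and $|u_M^f-u_M^g|$ are at most $\|f-g\|_\infty/y$.
\item[(b)] If $f=g$ outside a set of measure $\rho$, the distribution functions of $\nu_f$ and $\nu_g$ differ by at most $\rho$. If also $g\ge f$, then $|L_f(z)-L_g(z)|\le\rho\log(C/y)$.
\item[(c)] We have $|P_M^f|\ge y$ and, for $q\ge M$,
\[
\Big|\int_\T u_M^f\,d\theta-L_f(z)\Big|\le\frac CM\log\frac Cy,\qquad
\Big|u_q^f(\theta)-\frac1q\sum_{0\le n<q}u_M^f(\theta+n\omega)\Big|\le C\Big(\frac1M+\frac Mq\Big)\log\frac Cy .
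\]
\item[(d)] We have
\begin{equation}\label{der}
y\,\partial_yL_f(x+iy)=\int\frac{y^2\,d\nu_f(x')}{(x-x')^2+y^2}\le\frac C{\log(1/y)} .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), differentiate $u_M$ along the segment from $f$ to $g$ and bound the resolvent by $1/y$. The statement for $L$ then follows from (c).

On a bounded interval, the function $x'\mapsto\log|z-x'|$ first decreases and then increases, each time by at most $\log(C/y)$. Suppose the distribution functions of two probability measures on this interval differ by at most $\rho$. Integrating by parts, we see that their logarithmic potentials at $z$ differ by at most $2\rho\log(C/y)$, and by at most $\rho\log(C/y)$ if the difference of the distribution functions has constant sign. A perturbation of rank $j$ changes an eigenvalue counting function by at most $j$. This proves (b).

Cutting one bond is a perturbation of rank two. Hence the distribution function of $\nu_f$ is within $C/M$ of the averaged normalized counting function of $[1,M]$, which gives the first displayed estimate in (c). For the second, cut $[1,q]$ into blocks of length $M$ and two remainders, and average over the $M$ ways of doing so. Also, $1/P_M^f$ is the corner entry of the resolvent on $[1,M]$, so $|P_M^f|\ge y$.

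The identity in (d) follows from (\ref{thouless}). The inequality follows from the Craig--Simon bound $\nu_f([x-\sqrt y,x+\sqrt y])\le C/\log(1/y)$ \cite{CS}.
\end{proof}

\subsection{Random perturbations on towers}

Let $\omega$ be of Roth type and let $M$ be a large integer. The return times to an interval of length $M^{-4}$ lie in $[M^3,M^5]$. Cut this interval into $M^4$ equal pieces and discard those that meet a jump of the return time. On each remaining piece take a smooth bump that equals $1$ on all but a fraction $1/M$ of the piece, and copy it to every level of the first return tower over the piece.

We obtain functions $\chi_i:\T\to[0,1]$ with disjoint supports and $\|\chi_i\|_{C^j}\le C_jM^{9j}$. Let $X_i$ be the set of $\theta$ such that $\chi_i(\theta+n\omega)=1$ for all $|n|\le M$. These sets are disjoint, and
\[
|X_i|\le M^{-3},\qquad \sum_i|X_i|\ge1-C/M .
\]
For $e^{-\sqrt M}\le s\le1/M$, an \emph{$(s,M)$-shift} is the random function $\xi=s\sum_it_i\chi_i$, where the $t_i$ are independent and uniform on $[0,1]$. Thus $0\le\xi\le s$ and $\|\xi\|_{C^j}\le C_jsM^{9j}$.

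\begin{lemma}\label{wegner}
Let $f,B$ be continuous, and let $\mathcal I$ be a family of at most $CM/s$ intervals of length $s/M$. Let $n_I(\theta,t)$ be the number of eigenvalues in $I$ of the restriction of $H_{f-tB,\theta}$ to $[1,M]$. Suppose that
\begin{equation}\label{wh}
\frac1s\int_0^sn_I(\theta,t)\,dt\le4\qquad\text{for all }\theta\in\T,\ I\in\mathcal I .
\end{equation}
Then, with probability at least $1-e^{-M}$, we have $\nu_{f-\xi B}(I)\le C/M$ for all $I\in\mathcal I$.
\end{lemma}

\begin{proof}
We have $\nu_{f-\xi B}(I)\le C/M+\sum_iY_i$, where $Y_i=M^{-1}\int_{X_i}n_I(\theta,st_i)\,d\theta$. The $Y_i$ are independent, $0\le Y_i\le|X_i|$, and the sum of their means is at most $4/M$. Since $\sum|X_i|^2\le M^{-3}$, Hoeffding's inequality shows that $\sum Y_i>5/M$ has probability at most $e^{-2M}$. Now sum over $I\in\mathcal I$.
\end{proof}

\begin{corollary}\label{smooth}
With probability at least $1-e^{-M}$, for all $x\in\R$ and $0<y\le1/2$,
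\[
L_{f-\xi}(x+iy)\ge L_f(x+is)-\frac1{\sqrt{\log(1/s)}}-\frac{C\log(1/y)}M .
\]
\end{corollary}

\begin{proof}
For $B=1$ all eigenvalues move with speed one, so (\ref{wh}) holds for every interval of length $s/M$. Hence, with the stated probability, $\nu_{f-\xi}(I)\le C(|I|/s+1/M)$ for all intervals $I$. The integral in (\ref{der}) for $f-\xi$ is then at most $C(y/s+1/M)$.

Put $l=\log(1/s)$. By Lemma~\ref{comp}(a), $L_{f-\xi}(x+ils)\ge L_f(x+is)-1/l$. Lowering the imaginary part from $ls$ to $s/l$ costs at most $C(\log l)/l$, by (\ref{der}). Lowering it from $s/l$ to $y$ costs at most $C/l+C\log(1/y)/M$.
\end{proof}

\section{The upper bound. Proof of Theorem~\ref{upper}}\label{ub}

Let $q$ be a large denominator, and set
\[
M=\lceil\log^2q\rceil,\qquad D=\lceil q/\log^4q\rceil,\qquad y=D^{-r}\log q,\qquad T=\frac{q^{1+r}}{(\log q)^{4r+3}} .
\]
Then $1\le yT\le q/\log^2q$. By Jackson's theorem there is a real trigonometric polynomial $g$ of degree at most $D$ with $\|f-g\|_\infty\le CD^{-r}=Cy/\log q$.

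Let $z=x+iy$. The function $|P_M^g(\cdot,z)|^2$ is a trigonometric polynomial of degree at most $2MD$. So $u_M^g$ has at most $4MD$ intervals of monotonicity, and $\operatorname{Var}u_M^g\le CMD\log q\le Cq/\log q$. Now (\ref{DK}) and parts (a) and (c) of Lemma~\ref{comp} give
\[
u_q^f(\theta,x+iy)\ge L_f(x+iy)-\frac C{\log q}\ge\frac\gamma2\qquad\text{for all }\theta\text{ and }x .
\]
By Lemma~\ref{comp}(c), $U(w)=\log|P^f_q(\theta,w)|+\log(2T)$ is a positive harmonic function in the half-plane $\operatorname{Im}w>1/(2T)$. Harnack's inequality yields
\[
U(x+i/T)\ge\frac{U(x+iy)}{2yT}\ge\frac\gamma4\log^2q .
\]
Let $\mathcal C$ be the boundary of the rectangle $|\operatorname{Re}z|\le\|f\|_\infty+4$, $|\operatorname{Im}z|\le1/T$. On its vertical sides $|P_q^f|\ge2^q$. Therefore $|P_q^f(\theta,z)|\ge\exp(\frac\gamma5\log^2q)$ for all $z\in\mathcal C$ and all $\theta$.

Write $G_I$ for the resolvent at $z$ of the restriction of $H_{f,\theta}$ to $I\subset\Z$. For $m\in\{0,1\}$ and $n>q+1$, the resolvent identity gives
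\[
G_\Z(m,n)=G_\Z(m,1)\,G_{[2,q+1]}(2,q+1)\,G_{[2,\infty)}(q+2,n).
\]
The middle factor is $1/P_q^f(\theta+\omega,z)$. Hence $\sum_{n>q+1}|G_\Z(m,n)|^2\le T^4\exp(-\frac{2\gamma}5\log^2q)$ on $\mathcal C$, and the same bound holds for the sum over $n<-q$.

Finally, $e^{-itH_{f,\theta}}=\frac1{2\pi i}\oint_{\mathcal C}e^{-itz}G_\Z\,dz$, and $|e^{-itz}|\le e$ on $\mathcal C$ for $0\le t\le T$. So the norm of $e^{-itH_{f,\theta}}\delta_m$ outside $[-q,q+1]$ decays faster than any power of $q$, uniformly in these $t$. By the Cauchy--Schwarz inequality and the ballistic bound $M_{2p}(t)\le C_p(1+t)^{2p}$, these sites make a bounded contribution to $M_p(t)$. The other sites contribute at most $(q+2)^p$. \qed

\section{Green's functions under sparse perturbations}\label{gf}

For a matrix $X$ indexed by a subset of $\Z$ and $\lambda\ge0$, let
\[
\|X\|_\lambda=\sup_m\sum_n|X(m,n)|e^{\lambda|m-n|}.
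\]
This norm is submultiplicative, and it dominates the operator norm when $X$ is symmetric.

We write $G^{f,E}_\theta=(E-H_{f,\theta})^{-1}$ and $G^{f,E}(\theta)=G_\theta^{f,E}(0,0)$. Superscripts are dropped when they are clear. The symbol $1/G$ always refers to the function $G(\theta)$, and $\|G\|_\lambda$ includes the supremum over $\theta$.

Suppose $\|G\|_\lambda\le K$ with $K\ge1$. We use three elementary facts.
\begin{itemize}
\item Changing $E-f$ by a possibly complex function of size at most $v\le1/(2K)$ changes $G$ by at most $2K^2v$ in this norm, by the Neumann series.
\item By the resolvent identity, $\|\partial_\theta^jG\|_\lambda\le C_jK^{j+1}(1+\|f\|_{C^j})^j$.
\item $L_f(E)\ge\lambda$, because there are nonzero solutions that decay like $e^{-\lambda|n|}$ on a half-line.
\end{itemize}
We also use the interpolation inequality on an interval $I$,
\begin{equation}\label{interp}
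\|u\|_{C^k(I)}\le C\|u\|_{C^0(I)}^{1-k/k_1}\|u\|_{C^{k_1}(I)}^{k/k_1}+C|I|^{-k}\|u\|_{C^0(I)},\qquad k<k_1 .
\end{equation}

\begin{lemma}\label{krein}
Let $H$ be a Schr\"odinger operator, $E\in\R$, $G=(E-H)^{-1}$ and $\|G\|_\lambda\le K$. Let $S\subset\Z$ be a union of clusters of one or two sites, with diameters at most $\ell$ and mutual distances at least $D$. Let $\tilde H$ be a bounded operator obtained from $H$ by adding $1/W_n$ to the potential at each $n\in S$, where $W_n=0$ stands for a Dirichlet condition at $n$. Put
\[
\cM=\operatorname{diag}(W_n)-G|_{S\times S}.
\]
Suppose that the diagonal block of $\cM$ on each cluster has an inverse of norm at most $B$, and that $4KBe^{\lambda\ell-\delta D}\le1$ for some $0<\delta<\lambda$. Let $\tilde K=K+4K^2Be^{\lambda\ell}$.

Then $\tilde G=(E-\tilde H)^{-1}$ exists and $\|\tilde G\|_{\lambda-\delta}\le\tilde K$. If $\operatorname{dist}(n,S)\ge d$, then
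\begin{equation}\label{local}
\sum_m|\tilde G(n,m)-G(n,m)|\le\tilde Ke^{-\lambda d},\qquad |\tilde G(n,n)-G(n,n)|\le\tilde Ke^{-2\lambda d}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\cM_0$ be the block diagonal part of $\cM$. Then $\|\cM_0^{-1}\|_\lambda\le2Be^{\lambda\ell}$ and $\|\cM-\cM_0\|_{\lambda-\delta}\le Ke^{-\delta D}$. So $\|\cM^{-1}\|_{\lambda-\delta}\le4Be^{\lambda\ell}$. All the claims now follow from Krein's formula $\tilde G=G+G\cM^{-1}G$, in which $\tilde G$ is extended by zero to the Dirichlet sites.
\end{proof}

\section{Resonant intervals}\label{res}

From now on $\omega$ is of Roth type, and $r>0$, $0<\eps\le1/100$ and $\gamma\ge1$ are fixed. Set
\[
k=\lceil r\rceil,\qquad k_1=\lceil4k/\eps\rceil,\qquad \Lambda=100(\gamma+k_1)/\eps^2 .
\]
Let $A\ge100k$ be a constant, sufficiently large in terms of $k_1$. The constants $C,c>0$ may depend on all of these. They do not depend on the large parameter $N$ or on the stage of the construction. If $J$ is an interval, $mJ$ is the concentric interval of length $m|J|$. Cutoff functions are rescaled copies of a fixed smooth bump with values in $[0,1]$.

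All energies $E$ will satisfy $|E-e^\Lambda|\le1$, and all potentials will take values in $[-e^\Lambda/2,2e^\Lambda]$. Thus, for $|z-E|\le2$, the operator $z-H$ and the one-step transfer matrices have norm at most $e^{\Lambda+1}$, and
\begin{equation}\label{Pup}
|P_n(\theta,z)|\le e^{(\Lambda+1)n}.
\end{equation}
For $0<\sigma\le1/10$ put $\lambda_\sigma=\Lambda-1-\sigma$.

\begin{definition}
A \emph{configuration} of scale $N$ and defect $\sigma$ consists of a smooth potential $f$, an energy $E$ and an interval $J$ of length $1/N$ with the following properties, where $G=G^{f,E}$ and $\eta=N^{-A}$.
\begin{enumerate}
\item[(C1)] $\|f\|_{C^{k_1}}\le e^{\sqrt N}$ and $\|G\|_{\lambda_\sigma}\le e^{\sqrt N}$.
\item[(C2)] $\|1/G-\eta\|_{C^k(J)}\le\eta/2$, and $\sum_{n\ne0}|G_\theta(0,n)|\le\sigma G(\theta)$ for $\theta\in J$.
\item[(C3)] Every $x\in\R$ satisfies at least one of the conditions
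\begin{align*}
&\text{(near)}&&|x-E|\le1\quad\text{and}\quad L_f(x+ie^{-N^5})\ge\Lambda-2,\\
&\text{(far)}&&\nu_f([x-\sqrt\eta,x+\sqrt\eta])\le N^{-6}\quad\text{and}\quad L_f(x+ie^{-N^5})\ge\gamma+1-\sigma .
\end{align*}
\end{enumerate}
\end{definition}

Condition (C2) says that each visit of an orbit to $J$ carries a state that is concentrated at that site and has energy about $\eta$ below $E$.

\subsection{Creating a configuration}

\begin{lemma}\label{create}
Let $N$ be large, $\eta=N^{-A}$, $\sigma\le1/11$ and $\log N\le K\le N$. Let $F,h$ be smooth, let $G=G^{F,E}$, and let $J,J'$ be intervals with $|J|=1/N$ and $2J\subset J'$. Put $\alpha=1/G-h$ on $J'$. Assume the following.
\begin{enumerate}
\item[(P1)] $\|G\|_{\lambda_\sigma}\le K$, and $\|F\|_{C^{k_1}},\|h\|_{C^{k_1}}\le N^{k_1+1}$.
\item[(P2)] The return times to $J'$ are at least $D=\log^2N$, and $h\ge0$ is supported in $J'$.
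\item[(P3)] On $J'$ we have $G(\theta)\ge e^{-\Lambda}/2$, $\sum_{n\ne0}|G_\theta(0,n)|\le\sigma G(\theta)$ and $\alpha\ge\eta$. On $2J$ we have $\alpha\le K^{-2}$.
\item[(P4)] $L_F(x+i\eta)\ge\gamma+1-\sigma$ for all $x\in\R$.
\end{enumerate}
Let $\chi$ be a cutoff that equals $1$ on $J$ and is supported in $2J$. Then there is $f$ with
\begin{equation}\label{ferr}
\|f-(F+h+\chi\alpha)\|_{C^k}\le N^{-A/5}
\end{equation}
such that $(f,E,J)$ is a configuration of scale $N$ and defect $\sigma+C(\log N)^{-1/2}$.
\end{lemma}

\begin{proof}
Let $M=N^7$ and $s=N^{-A/4}$, and let $\xi$ be an $(s,M)$-shift. Put
\[
G_\xi=G^{F-\xi,E},\qquad\alpha_\xi=1/G_\xi-h,\qquad h_\xi=h+\chi(\alpha_\xi-\eta),\qquad f_2=F-\xi+h_\xi .
\]
We take $f=f_2-\xi_2$, where $\xi_2$ is an $(s_2,M)$-shift, $s_2=N^{-A_2}$, and $A_2$ is large in terms of $A$ and $k_1$.

By the resolvent identity, $\|\chi(\alpha_\xi-\alpha)\|_{C^k}\le sN^{C_1}$, where $C_1$ depends only on $k_1$. So (\ref{ferr}) holds if $A$ is large in terms of $k_1$. Also $\|f\|_{C^{k_1}}\le N^C$.

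\emph{Conditions (C1) and (C2).} Since $\xi\ge0$ and $s\ll1/K$, we have $G_\xi(\theta)\le G(\theta)$, and so $\alpha_\xi\ge\alpha\ge\eta$. It follows that $0\le h_\xi\le1/G_\xi-\eta$ on $J'$, and the second inequality is an equality on $J$. Hence $1/h_\xi-G_\xi(\theta)\ge\eta G_\xi(\theta)^2\ge c\eta$ wherever $h_\xi>0$. Lemma~\ref{krein}, with one-site clusters and $\delta=(\log N)^{-1/2}$, gives $\|G^{f_2,E}\|_{\lambda_\sigma-\delta}\le N^C$.

For $\theta\in J$, apply the lemma again, leaving out the perturbation at the site $0$, and call the result $\tilde G$. By (\ref{local}), the zeroth rows of $\tilde G$ and $G_\xi$ differ by at most $N^Ce^{-D}$ in $\ell^1$. Restoring the site $0$ is a rank one perturbation, so
\[
\frac1{G^{f_2,E}(\theta)}=\frac1{\tilde G(0,0)}-h_\xi(\theta)=\eta+O(N^Ce^{-D}),\qquad
\frac{G_\theta^{f_2,E}(0,n)}{G^{f_2,E}(\theta)}=\frac{\tilde G(0,n)}{\tilde G(0,0)} .
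\]
By (\ref{interp}), $\|1/G^{f_2,E}-\eta\|_{C^k(J)}\le\eta/4$. The sum over $n\neq0$ of the moduli of the ratios is at most $\sigma+1/N$. For large $A_2$, subtracting $\xi_2$ has a negligible effect on these estimates, so (C1) and (C2) hold.

\emph{The density of states away from $E$.} On $J'$ let $\varkappa(\theta)=\sum_nG_\theta(0,n)^2/G(\theta)^2$, so that $1\le\varkappa\le2$. If $\theta\in\bigcup X_i$, then $\xi(\theta+n\omega)=\xi(\theta)$ for $|n|\le M$. For such $\theta\in J'$, first order perturbation theory gives $\alpha_\xi=\alpha+\varkappa\xi+O(s^2K^4)$. Thus, outside a set of measure $C/M$,
\begin{equation}\label{lin}
f=f_1-\xi B+O(s/M),\qquad\text{where }f_1=F+h+\chi(\alpha-\eta),\quad B=1-\chi\varkappa .
\end{equation}
We claim that $f_1$ and $B$ satisfy (\ref{wh}) for all intervals $I$ of length $s/M$ at distance at least $1/(4K)$ from $E$.

Let $S$ be the set of $n\in[D,M-D]$ with $\theta+n\omega\in2J$. There are at most two other visits to $2J$ in $[1,M]$. At these we replace $B$ by $1$, which changes $n_I$ by at most $2$. Call the resulting $M\times M$ matrix $H(t)$, $0\le t\le s$.

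For $n\in S$ let $\varphi_n$ be $G_\theta(n,\cdot)/G_\theta(n,n)$, cut off at distance $D/3$ from $n$. On its support the potential of $H(t)$ differs from that of $H_{F,\theta}$ by $\delta_n/G_\theta(n,n)+O(K^{-2})$. Hence the vectors $(E-H(t))\varphi_n$ have norms at most $CK^{-2}$, and their supports are disjoint.

Let $H(t)\psi=x\psi$, where $\psi$ is a real unit vector and $|x-E|\ge1/(4K)$. Put $w^2=\sum_{n\in S}\psi(n)^2$ and $\varphi=\sum_{n\in S}\psi(n)\varphi_n$. Then
\[
w^2-\sigma w\le\langle\psi,\varphi\rangle=\frac{\langle\psi,(E-H(t))\varphi\rangle}{E-x}\le\frac{Cw}K ,
\]
so $w\le1/5$. Therefore $dx/dt\le-1+2w^2\le-1/2$. Each of the $M$ eigenvalues thus spends time at most $2s/M$ in $I$, and the claim follows.

Choose $\xi$ so that the conclusion of Lemma~\ref{wegner} holds for $f_1$, $B$ and a family of such intervals covering the spectrum outside $(E-\frac1{4K},E+\frac1{4K})$, and so that Corollary~\ref{smooth} holds for $F$. By (\ref{lin}), Lemma~\ref{comp}(b) and $\sqrt\eta\le s/M$,
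\[
\nu_f([x-\sqrt\eta,x+\sqrt\eta])\le C/M\le N^{-6}\qquad\text{if }|x-E|\ge1/(3K).
\]

\emph{The Lyapunov exponent.} Choose $\xi_2$ so that Corollary~\ref{smooth} holds for $f_2$. Adding $h_\xi$ to $F-\xi$ changes the exponent at $x+is_2$ by at most $|J'|\log(C/s_2)\le C/\log N$, because $|J'|\le1/D$. With the two applications of the corollary, this gives
\[
L_f(x+ie^{-N^5})\ge L_F(x+is)-C(\log N)^{-1/2}\qquad\text{for all }x .
\]
If $|x-E|\ge1/(3K)$, the far condition follows from (P4), since $s\ge\eta$. Otherwise $|x+is-E|\le1/(2K)$, so $L_F(x+is)\ge\lambda_\sigma$ and the near condition holds.
\end{proof}

\subsection{The inductive step}

\begin{theorem}\label{step}
Let $(f,E,J)$ be a configuration of large scale $N$ and defect $\sigma\le1/12$. Then there is a configuration $(f_+,E_+,J_+)$ of scale $N_+\ge e^N$ and defect at most $\sigma+CN^{-1/4}$ such that
\[
\|f_+-f\|_{C^r}\le1/N,\qquad\|f_+-f\|_\infty\le5N^{-A},\qquad|E_+-E|\le1/N .
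\]
Moreover, there are $T\ge N$ and a set $\Theta\subset\T$, with $|\Theta|\ge\eps^3/4$ and $|\Theta\,\triangle\,(\Theta+\omega)|\le1/N$, that have the following property. If $\|\tilde f-f_+\|_\infty\le10N_+^{-A}$, $\theta\in\Theta$ and $p\ge1$, then the moments for $H_{\tilde f,\theta}$ satisfy
\begin{equation}\label{abel}
\frac2T\int_0^\infty e^{-2t/T}M_p(t)\,dt\ge c_p\,T^{\frac{p-1}{1+r+5r\eps}-3\eps}.
\end{equation}
\end{theorem}

\begin{proof}
Write $G=G^{f,E}$, $\eta=N^{-A}$, $\lambda=\lambda_\sigma$, $\lambda'=\lambda-N^{-1/4}$ and $\ell=N^{1.1}$. The letter $\Gamma$ denotes quantities of the form $\exp(CN^{3/2})$.

Take an approximant $\omega_0$ of $\omega$ with denominator $q\in[N^2,N^{2.1}]$, and put
\[
\vartheta=q(\omega-\omega_0),\qquad Q=1/|\vartheta|,\qquad a=e^{-(1-\eps)\Lambda Q}.
\]
By (\ref{cfe}), $q\le Q\le N^{2.2}$. In particular $\Gamma=e^{o(Q)}$.

\medskip
\emph{Step 1: almost equally spaced visits to $J$.}
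Let $\theta_c\in q^{-1}\Z$ be within $1/q$ of the center of $J$. For $u\in\R$ and $n\in\Z$ set
\[
X(u,n)=\theta_c+n\omega-u\vartheta/q=\theta_c+n\omega_0-(u-n)\vartheta/q\in\T .
\]
Let $\dots<n_i<n_{i+1}<\dots$ be the integers $n$ with $\operatorname{dist}(n\omega_0,\Z)\le1/(4N)$. They form a $q$-periodic set. By Lemma~\ref{roth} and $|\omega-\omega_0|\le N^{-4}$, its gaps lie in $[N^{0.9},\ell]$.

The intervals $\{X(u,n_i):n_i-1<u<n_{i+1}\}$ lie in $J$. Those from one period are disjoint, since they lie within $\ell/(qQ)$ of distinct multiples of $1/q$. Their union $U$ satisfies
\begin{equation}\label{Umeas}
|U|\le(1+N^{-0.9})/Q .
\end{equation}

Given $\theta$, call $v\in\R$ a \emph{center} if $q\theta+v\vartheta\in\Z$. The centers form a progression with difference $Q$. For each center $v$ there is $n\in\Z$, unique modulo $q$, such that $\theta=X(u,n)$ with $u=v+n$. Then $\theta+m\omega=X(u,n+m)$ for all $m$. So the sites $m=n_i-n$ with $n_i-1<u<n_{i+1}$ are visits to $U$. We call them the \emph{cluster} of $v$. They lie within $\ell$ of $v$, and every visit to $U$ belongs to a cluster.

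A cluster is a single site unless $u=n_{i+1}-1+\tau$ for some $i$ and some $0<\tau<1$. In that case it is a pair of sites at distance $d=n_{i+1}-n_i$, with phases $\theta_1=X(u,n_i)$ and $\theta_2=X(u,n_{i+1})$.

\medskip
\emph{Step 2: tuning each cluster to the energy $E$.}
For a pair, let $G_{12}=G_{\theta_1}(0,d)$. By the Schur complement formula, the inverse of the $2\times2$ block of $G$ on the pair has off-diagonal entry $-1/P_{d-1}(\theta_1,E)$. Hence
\[
G_{12}\,P_{d-1}(\theta_1,E)=G(\theta_1)G(\theta_2)-G_{12}^2 .
\]
Since $G(\theta_1),G(\theta_2)\ge2$ and $|G_{12}|\le e^{\sqrt N-\lambda d}\le1$, (\ref{Pup}) gives $|G_{12}|\ge e^{-(\Lambda+1)d}$. Thus $\varrho=e^{2\lambda d}G_{12}^2$ is at least $e^{-5d}$, and its $C^{k_1}$ norm in $\theta_1$ is at most $e^{C\sqrt N}$.

Let $Y(\tau)=\exp(\frac1\tau-\frac1{1-\tau})$. Let $\mu:[0,1]\to[0,1]$ be smooth, with $\mu=0$ on $[0,\frac13]$ and $\mu=1$ on $[\frac23,1]$. Define $y$ on $U$ by $y=0$ at the phases of single sites, and by
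\[
y(\theta_1)=e^{-\lambda d}\,Y(\tau)^{-1}\varrho^{1-\mu(\tau)},\qquad y(\theta_2)=e^{-\lambda d}\,Y(\tau)\,\varrho^{\mu(\tau)}
\]
for pairs. Then $y(\theta_1)y(\theta_2)=G_{12}^2$. Put
\[
g(\theta)=\frac1{G(\theta)+y(\theta)}\quad\text{on }U,\qquad g=0\quad\text{outside }U .
\]
This function is smooth, because at $\tau=0$ and $\tau=1$ either $y$ or $1/y$ vanishes to infinite order. We claim that
\begin{equation}\label{gb}
0\le g\le\tfrac32\eta,\qquad\|g\|_{C^k}\le\eta N^{7k},\qquad\|g\|_{C^{k_1}}\le\Gamma .
\end{equation}
For single sites this follows from (C1) and (C2). For pairs it suffices, by symmetry, to consider $\theta_2$. Note that $|d\tau/d\theta_2|=qQ\le Q^2$.

If $\tau\ge\frac13$, the derivatives of $y(\theta_2)$ of order at most $k_1$ are bounded by $e^{C\sqrt N}e^{(5k_1-\lambda)d}\le e^{-d}$, which suffices. If $\tau\le\frac13$, then $g=(1/G)(1+e^w)^{-1}$ with $w=-\lambda d+\log Y-\log G(\theta_2)$. Here $1/\tau\le|w|+C\ell$, and all derivatives of $(1+e^w)^{-1}$ in $w$ are $O(e^{-|w|})$. So each derivative in $\tau$ costs at most $C\ell^2$, and the $C^k$ norm of $g$ is at most $C\eta(\ell Q)^{2k}$. The $C^{k_1}$ bound follows in the same way from (C1). This proves (\ref{gb}).

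For the perturbation $g$, the cluster blocks of the matrix $\cM$ of Lemma~\ref{krein} are
\begin{equation}\label{blocks}
(0)\qquad\text{or}\qquad\begin{pmatrix}y(\theta_1)&-G_{12}\\-G_{12}&y(\theta_2)\end{pmatrix}.
\end{equation}
The second matrix has the eigenvalues $0$ and $y(\theta_1)+y(\theta_2)\ge2|G_{12}|\ge e^{-C\ell}$.

\medskip
\emph{Step 3: the next resonant interval.}
Let $\Delta=e^{-N^{3/2}}$, $E_+=E-\Delta$ and $G'=G^{f,E_+}$. As operators,
\begin{equation}\label{shift}
G'=G+\Delta G^2+O(\Delta^2e^{3\sqrt N}),\qquad c\le G^2\le e^{2\sqrt N}.
\end{equation}
So at the energy $E_+$ the zero eigenvalue of each block (\ref{blocks}) moves below $-c\Delta$, while the other eigenvalue stays above $\Delta$. Lemma~\ref{krein}, with $D=Q/3$ and $\delta=N^{-1/4}$, shows that $\hat G=G^{f+g,E_+}$ satisfies $\|\hat G\|_{\lambda'}\le\Gamma$.

Let $J'\subset J$ be the interval of length $Q^{-3}$ centered at $\theta_c+1/(2q)$. Its return times exceed $Q^{5/2}$. For $\theta\in J'$ all centers satisfy $|v|\ge Q/2-1$. So every visit to $J'$ is at distance at least $Q/2-2\ell$ from the clusters. By (\ref{local}), $|\hat G(\theta)-G'(\theta)|\le\Gamma e^{-\lambda Q}$ on $J'$. Since $(1-k/k_1)\lambda'>(1-\eps)\Lambda$, (\ref{interp}) gives
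\begin{equation}\label{hat}
\|1/\hat G-1/G'\|_{C^k(J')}\le a .
\end{equation}
Let $\chi'$ be a cutoff that equals $1$ on $\frac12J'$ and is supported in $J'$. Put
\[
a_1=a^{1-\eps/2},\qquad h=\chi'\,(1/G'-a_1),\qquad V=f+g+h .
\]
Then $0\le h\le2\eta$, $\|h\|_{C^k}\le\eta N^{7k}$ and $\|h\|_{C^{k_1}}\le\Gamma$.

\medskip
\emph{Step 4: a bounded solution with nonzero current.}
In each cluster of the orbit of $0$ choose one site $m_j$, numbered in increasing order. In a pair we take the first site if $\tau\le\frac12$, and the second site otherwise. Then $|m_{j+1}-m_j-Q|\le2\ell$.

Let $|\theta|\le Q^{-3}$. The centers of $\theta$ are within $1/Q$ of those of $0$. So each cluster of $\theta$ contains exactly one $m_j$. At its other site, if there is one, $y\ge e^{-C\ell}$.

Apply Lemma~\ref{krein} to $H_{f,\theta}$ at the energy $E$, with Dirichlet conditions at the $m_j$ and the perturbation $g+h$ at all other sites. Compared with (\ref{blocks}), the diagonal entry at $m_j$ is now $-G(\theta+m_j\omega)\le-1$. So a pair block has one eigenvalue at most $-1$ and one at least $e^{-C\ell}$. At the sites where $h>0$, the entry is $1/h-G\ge G'-G\ge c\Delta$, by (\ref{shift}). Hence the Dirichlet Green's function $G^D$ of $H_{V,\theta}$ at $E$ satisfies $\|G^D\|_{\lambda'}\le\Gamma$, and so do its $\theta$-derivatives of order at most $k_1$.

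The vector $w_j=\delta_{m_j}+G^D(\delta_{m_j-1}+\delta_{m_j+1})$ is supported in $(m_{j-1},m_{j+1})$ and obeys $|w_j(n)|\le\Gamma e^{-\lambda'|n-m_j|}$. It satisfies
\begin{equation}\label{wj}
(E-H_{V,\theta})w_j=d_j\delta_{m_j}-t_{j-1}\delta_{m_{j-1}}-t_j\delta_{m_{j+1}}
\end{equation}
for some real $d_j$, where $t_j=G^D(m_j+1,m_{j+1}-1)$ is the reciprocal of a determinant. By (\ref{Pup}),
\begin{equation}\label{tj}
|t_j|\ge2b,\qquad\|t_j\|_{C^{k_1}}\le\Gamma e^{-\lambda'Q}\le e^{3Q}b,\qquad\text{where } b=\tfrac12e^{-(\Lambda+1)(Q+2\ell)} .
\end{equation}
Here and in the rest of this step, norms are taken on the interval $|\theta|\le Q^{-3}$.

To estimate $d_j$, take the null vector $\mathbf n$ of the block (\ref{blocks}) on the cluster of $m_j$, with $\mathbf n(m_j)=1$. Its other entry, if any, is $G_{12}/y$, of modulus at most $e^{C\ell}$. Let $\varphi=G_\theta\mathbf n$. On the cluster $g\varphi=\mathbf n$. So $\varphi$ is an eigenvector with eigenvalue $E$ of $H_{f,\theta}$ perturbed by $g$ on this cluster alone. Also $\varphi(m_j)\ge1$ and $|\varphi(n)|\le\Gamma e^{-\lambda|n-m_j|}$. Pairing (\ref{wj}) with $\varphi$ gives
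\[
d_j\varphi(m_j)=t_{j-1}\varphi(m_{j-1})+t_j\varphi(m_{j+1})-{\sum_n}'(g+h)(\theta+n\omega)\,\varphi(n)w_j(n),
\]
where the sum omits the cluster of $m_j$. Its nonzero terms have $|n-m_j|\ge Q/2-2\ell$. Hence $|d_j|\le\Gamma e^{-\lambda'Q}$. Since $\|d_j\|_{C^{k_1}}\le\Gamma$, (\ref{interp}) gives $\|d_j\|_{C^k}\le a/3$.

Put
\[
s_j=\sqrt{t_j^2-b^2},\qquad\kappa_j=d_j-s_{j-1}-s_j .
\]
All derivatives of $\sqrt{u^2-1}$ are bounded on $|u|\ge2$. So (\ref{tj}) gives $\|s_j\|_{C^{k_1}}\le Ce^{3k_1Q}b\le a/3$, and
\begin{equation}\label{kap}
\|\kappa_j\|_{C^k}\le a,\qquad\|\kappa_j\|_{C^{k_1}}\le\Gamma .
\end{equation}
Define numbers $\zeta_j$ of modulus one by $\zeta_0=1$ and $t_j\zeta_{j+1}=(s_j+ib)\zeta_j$. Then $t_{j-1}\zeta_{j-1}=(s_{j-1}-ib)\zeta_j$. By (\ref{wj}), the sequence $\zeta=\sum_j\zeta_jw_j$ solves the eigenvalue equation at $E$ for the potential
\begin{equation}\label{chain}
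V(\theta+n\omega)+\sum_j\kappa_j(\theta)\,\delta_{m_j}(n).
\end{equation}
It satisfies $\zeta(m_j)=\zeta_j$ and $|\zeta|\le\Gamma_0$, where $\Gamma_0$ is a fixed quantity of type $\Gamma$. Its current $\operatorname{Im}\big(\overline{\zeta(n)}\,\zeta(n+1)\big)$ does not depend on $n$. Evaluating it at $n=m_j$, we find that it equals $b$.

\medskip
\emph{Step 5: the new potential.}
Choose a denominator $R$ with
\[
a^{-(1-2\eps)/r}\le R\le a^{-(1-\eps)/r},
\]
and put $N_+=8R$ and $\eta_+=N_+^{-A}$. Let $I$ be the interval of length $\eps^2/R$ centered at $0$. The levels of the tower $\cT=\bigcup_{0\le n<R}(I+n\omega)$ are disjoint, and the gaps between them are longer than $1/(4R)$. So there is an interval $J_+$ of length $1/N_+$ with $2J_+\subset\frac12J'\setminus\cT$.

Let $\chi_I$ be a cutoff that equals $1$ on $\frac12I$ and is supported in $I$, and let $\chi_\cT=\sum_{0\le n<R}\chi_I(\cdot-n\omega)$. Let $M=\lceil Q^3\rceil$, and let $\xi$ be an $(a,M)$-shift for which Corollary~\ref{smooth} holds with $f+g$ in place of $f$. Put
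\[
F=f+g-(1-\chi_\cT)\,\xi+\sum_{j:\ 0\le m_j<R}(\chi_I\kappa_j)(\cdot-m_j\omega).
\]
By (\ref{kap}),
\begin{equation}\label{Fb}
\|F-f-g\|_{C^i}\le CaR^i\quad(0\le i\le k),\qquad\|F\|_{C^{k_1}}\le\Gamma R^{k_1}.
\end{equation}
We check the hypotheses of Lemma~\ref{create} for $F,h,E_+,J_+,J'$, with scale $N_+$, defect $\sigma+N^{-1/4}$, and $K$ of type $\Gamma$.

Let $G^F=G^{F,E_+}$. The Neumann series gives $\|G^F-\hat G\|_{\lambda'}\le\Gamma a$, so (P1) holds. Condition (P2) holds since $\log N_+\le CQ$. On $J'$, the zeroth rows of $G^F$ and $G$ differ by at most $1/N$ in $\ell^1$, as we see by comparing $G$, $G'$, $\hat G$ and $G^F$ in turn. With (C2), this gives the first two inequalities of (P3).

By (\ref{hat}), (\ref{Fb}) and the resolvent identity, $\|1/G^F-1/G'\|_{C^i(J')}\le\Gamma aR^i$ for $i\le k$. Moreover $1/G'-h\ge a_1$ on $J'$, with equality on $\frac12J'$. Since $\Gamma a\ll a_1$, the function $\alpha=1/G^F-h$ satisfies
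\begin{equation}\label{al}
\alpha\ge a_1/2\ge\eta_+\ \text{ on }J',\qquad\|\alpha\|_{C^i(2J_+)}\le2a_1R^i\quad(0\le i\le k).
\end{equation}
As $2a_1\le K^{-2}$, this completes (P3).

For (P4), suppose first that $x$ satisfies the far condition for $f$. Since $\|F-f\|_\infty\le2\eta$, we have $L_F(x+i\eta^{2/3})\ge\gamma+1-\sigma-2\eta^{1/3}$, and the integral in (\ref{der}) for $F$ is at most $N^{-6}+4y^2/\eta$. Integrating from $\eta_+$ to $\eta^{2/3}$, we get
\[
L_F(x+i\eta_+)\ge\gamma+1-\sigma-4\eta^{1/3}-CQN^{-6}\ge\gamma+1-\sigma-N^{-1/4}.
\]
Now suppose that $x$ satisfies the near condition. Since $g\ge0$, Lemma~\ref{comp}(b) and (\ref{Umeas}) give
\[
L_{f+g}(x+ia)\ge\Lambda-2-|U|\log(C/a)\ge\eps\Lambda-3 .
\]
By the choice of $\xi$, $L_{f+g-\xi}(x+i\eta_+)\ge\eps\Lambda-4$. The functions $u_M^F$ and $u_M^{f+g-\xi}$ at $x+i\eta_+$ agree unless one of $\theta+\omega,\dots,\theta+M\omega$ lies in $\cT$. This happens on a set of measure at most $(R+M)|I|\le2\eps^2$. On that set, $u_M^F\ge M^{-1}\log\eta_+\ge-1$ and $u_M^{f+g-\xi}\le\Lambda+1$. By Lemma~\ref{comp}(c),
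\[
L_F(x+i\eta_+)\ge\eps\Lambda-5-2\eps^2(\Lambda+2)\ge\gamma+1 .
\]

Lemma~\ref{create} now produces the configuration $(f_+,E_+,J_+)$. By (\ref{Fb}) and (\ref{al}), the $C^r$ norms of $F-f-g$ and $\chi\alpha$ are at most $Ca_1R^r\le Ca^{\eps/2}$. Together with (\ref{ferr}) and the bounds for $g$ and $h$, this gives the stated estimates for $f_+-f$.

\medskip
\emph{Step 6: transport along the tower.}
Let $T=\Gamma_0^2R/b$. By the definitions of $R$ and $b$,
\begin{equation}\label{TR}
e^{\Lambda Q}\le T\le R^{1+r+5r\eps}.
\end{equation}
Let $\Theta$ be the set of points $\theta+n_0\omega$, where $\theta\in\frac12I$, $R/3\le n_0\le2R/3$, and $n_0$ is within $\eps Q$ of some $m_j$. Then $|\Theta|\ge\eps^3/4$ and $|\Theta\,\triangle\,(\Theta+\omega)|\le C/Q$.

Fix such $\theta$ and $n_0$. The moments at the phase $\theta+n_0\omega$ are those of the states $\delta_{n_0}$ and $\delta_{n_0+1}$ under $H_{\tilde f,\theta}$, with position measured from $n_0$. Since $2J_+$ misses $\cT$, the sequence $\tilde f(\theta+n\omega)$ differs from (\ref{chain}) by at most $2N_+^{-A/5}\le1/T$ for $0\le n<R$. Since $|\zeta(m_j)|=1$, there is $n_1\in\{n_0,n_0+1\}$ with $|\zeta(n_1)|\ge ce^{-\eps(\Lambda+1)Q}$.

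For $|x-E|\le1/T$ let $\psi=(x+i/T-H_{\tilde f,\theta})^{-1}\delta_{n_1}$. Define $\mathbf c(n)=(c_1,c_2)$ by requiring that $\psi=c_1\zeta+c_2\bar\zeta$ at the sites $n$ and $n+1$. Variation of constants gives, for $0\le n<R$,
\[
\mathbf c(n)-\mathbf c(n-1)=\frac{v(n)\psi(n)-\delta_{n_1}(n)}{2ib}\,\big(\overline{\zeta(n)},-\zeta(n)\big),\qquad|v(n)|\le\frac3T .
\]
In the $\ell^1$ norm on $\mathbb C^2$, the term containing $v(n)$ is at most $3\|\mathbf c(n-1)\|/R$, and the source term at $n_1$ has norm $|\zeta(n_1)|/b$. Hence $\|\mathbf c(n)\|\ge c|\zeta(n_1)|/b$ throughout at least one of the intervals $[0,n_1)$ and $[n_1,R)$.

If $m_j$ and $m_{j+1}$ lie in this interval, then
\[
\begin{pmatrix}\psi(m_j)\\\psi(m_{j+1})\end{pmatrix}
=\begin{pmatrix}\zeta_j&\bar\zeta_j\\\zeta_{j+1}&\bar\zeta_{j+1}\end{pmatrix}\mathbf c(m_j)+O\Big(\frac QR\|\mathbf c(m_j)\|\Big).
\]
The determinant of the matrix has modulus $2b/|t_j|\ge e^{-3Q}$, which is much larger than $Q/R$. So $|\psi(m_j)|+|\psi(m_{j+1})|\ge ce^{-3Q}|\zeta(n_1)|/b$. There are at least $cR/Q$ such $j$ with $m_j$ and $m_{j+1}$ at distance at least $R/6$ from $n_0$.

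By Plancherel's theorem, the left side of (\ref{abel}) is at least
\[
\frac1{2\pi T}\int_{|x-E|\le1/T}\sum_n|n-n_0|^p|\psi(n)|^2\,dx
\ \ge\ c_p\,\frac{R^{p+1}e^{-6Q-2\eps(\Lambda+1)Q}}{Q\,T^2b^2}
\ \ge\ c_p\,R^{p-1}e^{-3\eps\Lambda Q}.
\]
Now (\ref{TR}) gives (\ref{abel}).
\end{proof}

\section{Power-law spreading. Proof of Theorem~\ref{main}}\label{end}

Part 1 was deduced from Theorem~\ref{upper} in Section~\ref{cf}. For part 2 we first need one configuration.

Let $F(\theta)=2e^{\gamma+1}\cos2\pi\theta$ and $E=e^\Lambda$. Herman's bound \cite{Her83} gives $L_F\ge\gamma+1$ at all energies. We have $E-F\ge0.9\,e^\Lambda$, while the hopping term has norm $2e^{\Lambda-1}$ in $\|\cdot\|_{\Lambda-1}$. So the Neumann series for $G=G^{F,E}$ gives
\[
\|G\|_{\Lambda-1}\le1,\qquad|1/G-(E-F)|\le1,\qquad\sum_{n\ne0}|G_\theta(0,n)|\le G(\theta)/20 .
\]
Let $N_0$ be a large integer, let $J$ be any interval of length $1/N_0$, and let $J'=4J$. Put $h=\chi'(1/G-N_0^{-A})$, where $\chi'$ is a cutoff that equals $1$ on $2J$ and is supported in $J'$. Then Lemma~\ref{create} applies with $K=N_0$ and $\sigma=1/20$. It gives a configuration $(f_0,E_0,J_0)$ of scale $N_0$.

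Iterating Theorem~\ref{step}, we obtain configurations $(f_j,E_j,J_j)$ of scales $N_j$ with $N_{j+1}\ge e^{N_j}$, together with times $T_j\to\infty$ and sets $\Theta_j$. If $N_0$ is large, all defects stay below $1/12$, and all energies and potentials stay in the ranges fixed in Section~\ref{res}. The $f_j$ converge in $C^r$ to a function $f$, and $\|f-f_j\|_\infty\le10N_j^{-A}$.

Let $y_j=N_j^{-A/2}$. In both cases of (C3), $L_{f_j}(x+iy_j)\ge\gamma$. By Lemma~\ref{comp}(a), $L_f(x+iy_j)\ge\gamma-10y_j$. Letting $j\to\infty$, we get $L_f(x)\ge\gamma$ for every real $x$.

The set $\Theta_\infty=\limsup_j\Theta_j$ has measure at least $\eps^3/4$. Since $\sum_j|\Theta_j\,\triangle\,(\Theta_j+\omega)|<\infty$, it is invariant under the rotation up to a null set. By ergodicity it has full measure.

Let $\theta\in\Theta_\infty$ and $p\ge1$. Then (\ref{abel}) holds for $H_{f,\theta}$ with $T=T_j$ for infinitely many $j$. A bound $M_p(t)\le C(1+t)^s$ would make its left side $O(T_j^s)$. Therefore
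\[
\beta^+(p)\ge\frac1p\Big(\frac{p-1}{1+r+5r\eps}-3\eps\Big)\ge\Big(1-\frac1p\Big)\frac1{1+r}-8\eps .
\]
Since $\eps$ can be taken arbitrarily small and $\gamma$ arbitrarily large, the theorem follows. \qed

\end{document}
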